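\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\calclayout

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\res}{res}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Tw}{\mathrm{Tw}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Conn}{\mathrm{Conn}}
\newcommand{\RH}{\mathrm{RH}}
\newcommand{\FF}{\mathrm{FF}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\perf}{\mathrm{perf}}
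\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Xfrak}{\mathfrak{X}}
\newcommand{\afr}{\mathfrak{a}}
\newcommand{\bfr}{\mathfrak{b}}
\renewcommand{\tilde}{\widetilde}

\begin{document}

\title[Moduli of relative $(\varphi,\Gamma)$-modules]{Moduli of relative $(\varphi,\Gamma)$-modules and a $p$-adic twistor space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth proper rigid space. Over a $p$-adic field, we prove that families of relative $(\varphi,\Gamma)$-modules on $X$ form a rigid analytic Artin stack. The case of a point is the representability conjecture of Emerton-Gee-Hellmann, recently proved by Mikami. Over an algebraically closed field, we construct an Artin stack over the Fargues-Fontaine curve which is a $p$-adic analogue of the Deligne-Hitchin twistor space. Its fiber at infinity classifies $v$-vector bundles, and representations of the fundamental group form an open substack. As an application, we compare the Betti and de Rham moduli stacks analytically near every de Rham local system.
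\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
\subsection{Background}
Let $K$ be a finite extension of $\QQ_p$. Kedlaya-Pottharst-Xiao proved in \cite{KPX} that the cohomology of an affinoid family of $(\varphi,\Gamma_K)$-modules over the Robba ring is finite. In \cite{Mik1}, Mikami extended finiteness and duality to much more general coefficients, including all Banach algebras. One of his motivations was the conjecture of Emerton-Gee-Hellmann \cite{EGH} that the moduli stack of these modules is a rigid analytic Artin stack. The difficulty is to find charts around the non-classical points. Mikami proved this conjecture in \cite{Mik2}.

These results concern the space $\Spa K$. For a general rigid space $X$, Kedlaya-Liu \cite{KL1} introduced \textit{relative $(\varphi,\Gamma)$-modules}, that is, vector bundles on the relative Fargues-Fontaine curve of $X$. They include all $\QQ_p$-local systems. For smooth proper $X$, finiteness and duality theorems for their cohomology are given in \cite{KL2,ALM,LNRZ}. Ansch\"utz-Le Bras-Rodr\'{\i}guez Camargo-Scholze \cite{ALRS} identify them with vector bundles on the $p$-adic twistor stack of $X$, and propose to view this as non-abelian $p$-adic Hodge theory.

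There are two moduli problems in this setting. The first is arithmetic: for $X$ over $K$, one varies the coefficients, as in \cite{EGH}. The second is geometric. For a complex projective manifold, the twistor space of Hitchin and Deligne is an analytic family over $\mathbb{P}^1$. Its special fibers are moduli of Higgs bundles, and its other fibers are at once the Betti and the de Rham moduli space (\cite{Sim}). By Fargues' analogy between the twistor line and the Fargues-Fontaine curve, one expects a similar family over that curve. Its fiber at infinity should be the stack of $v$-vector bundles, which was introduced as a $v$-stack by Heuer \cite{Heu} and described for curves by Heuer-Xu \cite{HX}.

In this paper, we prove that both problems are represented by Artin stacks, for every smooth proper $X$ and in every rank.

\subsection{Statements of the main results}
Let $X$ be a smooth proper rigid space over $K$. For an affinoid $\QQ_p$-algebra $A$, let $\Xfrak_{X,n}(A)$ be the groupoid of relative $(\varphi,\Gamma)$-modules of rank $n$ on $X$ with coefficients in $A$ (Definition \ref{def:arith}). For $X=\Spa K$, this is the analytic Emerton-Gee stack.

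\begin{theorem}[Theorem \ref{thm:arith}]\label{intro:arith}
The stack $\Xfrak_{X,n}$ is a rigid analytic Artin stack.
\end{theorem}

Next, let $C/\QQ_p$ be complete and algebraically closed, and let $X$ be smooth and proper over $C$. The Fargues-Fontaine curve $\FF_C$ is covered by affinoids $\Spa B_I(C^\flat)$, and it has a point $\infty$ with residue field $C$. For a Banach $B_I(C^\flat)$-algebra $A$, let $\Tw_{X,n}(A)$ be the groupoid of compatible systems of finite projective modules of rank $n$ over the rings
$$B_I(R^\flat)\hot_{B_I(C^\flat)}A,$$
where $\Spa(R,R^+)$ runs through affinoid perfectoid spaces over $X$. We call $\Tw_{X,n}\to \FF_C$ the \textit{twistor space} of $X$. For connected $X$, let $\Rep_n(\pi_1X)$ be the stack over $\FF_C$ of continuous representations of rank $n$ of the \'etale fundamental group.

\begin{theorem}[Theorem \ref{thm:twistor}, Theorem \ref{thm:betti}]\label{intro:twistor}
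\leavevmode
\begin{enumerate}
\item The stack $\Tw_{X,n}$ is an Artin stack locally of finite type over $\FF_C$.
\item Its sections are the relative $(\varphi,\Gamma)$-modules of rank $n$ on $X$, and its fiber at $\infty$ classifies $v$-vector bundles of rank $n$ on $X$.
\item If $X$ is connected, there is an open immersion $\Rep_n(\pi_1X)\hookrightarrow \Tw_{X,n}$.
\end{enumerate}
\end{theorem}

Suppose that $X$ is connected and comes from $X_0$ over $K$. The stack of integrable connections of rank $n$ on $X_0$ is the increasing union of substacks $\Conn^a_n$, defined by a lower bound on the radius of convergence. Every affinoid family lies in one of them.

\begin{theorem}[Theorem \ref{thm:dR}, Corollary \ref{cor:RH}]\label{intro:RH}
For every $a$, there are a neighborhood $D\subset\FF_C$ of $\infty$ and a morphism
$$\RH\colon \Conn_n^a|_D\to \Tw_{X,n}|_D$$
which is formally \'etale over $D^*=D\setminus\{\infty\}$. Let $\LL$ be a de Rham $\ZZ_p$-local system of rank $n$ on $X_0$. For $a$ large and $D$ small, $\RH$ maps an open neighborhood of the section $D_{\dR}(\LL)$ of $\Conn^a_n|_{D^*}$ into $\Rep_n(\pi_1X)$, and it sends this section to $\LL$.
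\end{theorem}

Thus, once a point of $D^*$ is chosen, every connection close to $D_{\dR}(\LL)$ has a $p$-adic monodromy representation. It varies analytically, and it has the same deformations as the connection.

Let us explain the proofs. Both stacks classify descent data for a cosimplicial Banach algebra, which comes from a perfectoid cover of $X$. There are three steps.
\begin{itemize}
\item Such a stack is an Artin stack as soon as its \v{C}ech complexes are contractible modulo compact operators (Theorem \ref{thm:criterion}). We lift a given family approximately to a polydisc and apply Kuranishi's method there. This gives a chart through the whole family at once, so non-classical points need no separate treatment.
\item Linear maps in characteristic $p$ lift to period rings with a controlled error (Lemma \ref{lem:lift}). This reduces our estimates to characteristic $p$, for arbitrary coefficients.
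\item On a toric chart, small elements $\gamma$ of the Galois group have a uniform gap in the spectrum of $\gamma-1$. The resulting spectral projectors replace decompletion, and they make restriction maps compact (Proposition \ref{prop:local}).
\end{itemize}

\begin{remark}
The first step adapts the method of \cite{Kur}. In \cite{Mik2}, Mikami instead constructs convergent versal deformations and proves openness of versality. We do not use his theorem. He also determines the dimension of $\Xfrak_{\Spa K,n}$ and proves that it is a normal local complete intersection; we prove nothing of this kind for general $X$. The third step is a form of the Tate-Sen method (\cite{BC}). We globalize it by the Cartan-Serre argument, with many nested covers as in \cite{Sch1}.
\end{remark}

\begin{remark}
The proof of Theorem \ref{intro:twistor} (3) uses the idea behind Faltings' small representations \cite{Fal}. The functor $\RH$ is a convergent form of Scholze's construction in \cite[Section 7]{Sch1}. Related functors on small objects appear in \cite{MT,LMNQ}, and overconvergent de Rham period rings are studied in \cite{Wie}. A non-abelian comparison theorem for pro-algebraic homotopy types is proved in \cite{Ols}. The point of Theorem \ref{intro:RH} is that, by Theorem \ref{intro:twistor}, the comparison holds on an open neighborhood in the moduli stack.
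\end{remark}

\subsection{Outline of the paper}
Section 1 contains the representability criterion. In Section 2, we study period rings with Banach coefficients. In Section 3, we prove the finiteness theorem which the criterion requires. In Section 4, we deduce the representability of the two stacks. In Section 5, we study the Betti and de Rham loci of the twistor space.

\subsection{Convention}
\begin{itemize}
\item A Banach ring is a commutative $\QQ_p$-algebra, complete for a submultiplicative non-archimedean norm, in which $p$ is topologically nilpotent. Perfectoid algebras and reduced affinoid algebras in characteristic $p$ carry the spectral norm.
\item All linear maps, homotopies, group actions and cochains are continuous. An operator $u$ is topologically nilpotent if $\|u^k\|\to0$. Complexes lie in degrees $\geq0$ unless they are augmented.
\item For a strongly noetherian Banach ring $B$, we write $\Aff_B$ for the category of complete affinoid pairs topologically of finite type over $(B,B^\circ)$. We omit the rings of integral elements from the notation.
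\item An \textit{Artin stack} over $B$ is an \'etale stack on $\Aff_B$ whose diagonal is representable by adic spaces locally of finite type, and which admits a smooth surjection from an adic space locally of finite type over $B$.
\item We write $\TT^d$ for the torus $\{|T_i|=1\}$, and $W^{\perf}$ for a completed perfection. For affinoids over a field, $V'\Subset V$ means that $V'$ is relatively compact in $V$.
\end{itemize}

\section{Fredholm complexes and Artin stacks}
\subsection{Fredholm complexes}
Let $A$ be a Banach ring, and let $c_0(A)$ be the module of null sequences in $A$.

\begin{definition}
\leavevmode
\begin{enumerate}
\item A Banach $A$-module is \textit{projective} if it is a direct summand of $c_0(A)$.
\item A linear map has \textit{finite rank} if it factors through some $A^r$. It is \textit{compact} if it is a norm limit of maps of finite rank.
\item A complex of projective Banach modules is \textit{Fredholm} if there is an operator $h$ of degree $-1$ such that $1-dh-hd$ is compact in each degree.
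\end{enumerate}
\end{definition}

By the open mapping theorem, maps out of a projective module lift along surjections. Hence a bounded acyclic complex of projective modules is contractible. Consider the additive category of projective Banach modules modulo compact maps, and let $\Kcal(A)$ be its homotopy category of complexes. A complex is Fredholm if and only if it is zero in $\Kcal(A)$.

We call a complex \textit{elementary} if it is $\bigoplus_{m\geq0}[N^m\xrightarrow{1}N^m]$, where $N^m\cong c_0(A)$ is placed in degrees $m$ and $m+1$.

\begin{lemma}\label{lem:structure}
If $L$ is Fredholm, then $L\oplus Q\cong P\oplus Q'$, where $Q,Q'$ are elementary and $P$ is a complex of finite free modules.
\end{lemma}
\begin{proof}
Suppose inductively that $L$ has finite free terms in degrees $<m$. By the Eilenberg swindle, $L^m\oplus c_0(A)\cong c_0(A)$. After adding $[c_0(A)\xrightarrow{1}c_0(A)]$ in degrees $m,m+1$, we may therefore assume $L^m=c_0(A)$.

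Since $L^{m-1}$ is finite, $hd=1-\kappa$ on $L^m$ with $\kappa$ compact. Write $L^m=A^r\oplus N$, where $A^r$ consists of the first $r$ coordinates, and let $q$ be the projection to $N$. For large $r$ we have $\|q\kappa\|<1$. Then $qhd|_N$ is invertible, so $d|_N$ is split injective. The subcomplex $[N\to dN]$ is contractible and split in each degree, so it is a direct summand. Its complement is Fredholm and finite free in degrees $\leq m$. Each degree is changed at most twice, so the process converges.
\end{proof}

\begin{lemma}\label{lem:Cp}
A complex $L$ of projective Banach $A$-modules is Fredholm if $L\hot_{\QQ_p}\CC_p$ is Fredholm over $A\hot_{\QQ_p}\CC_p$.
\end{lemma}
\begin{proof}
Choose a linear form $\ell\colon\CC_p\to\QQ_p$ with $\ell(1)=1$, and replace the given homotopy $h$ by $(1\otimes\ell)h|_L$. A compact operator over $A\hot\CC_p$ is a limit of sums of maps $x\mapsto f(x)(v\otimes c)$, with $v\in L$ and $c\in\CC_p$. Our operation turns such a map into $x\mapsto (1\otimes\ell)(cf(x))v$, which has finite rank.
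\end{proof}

\subsection{Shrinking}
Let $\tilde A$ be a strongly noetherian Banach ring, and let $\afr=(f_1,\dots,f_r)$ be an ideal. We give
$$\tilde A_k=\tilde A\langle y_1,\dots,y_r\rangle/(p^ky_i-f_i)$$
the quotient norm. It is a rational localization of $\tilde A$, and $\tilde A_k/\afr=\tilde A/\afr$. To \textit{shrink along $\afr$} means to base change to $\tilde A_k$ for large $k$. This does not increase norms.

\begin{lemma}\label{lem:shrink}
Let $M,N$ be projective Banach $\tilde A$-modules.
\begin{enumerate}
\item An element of $M$, or a linear map $M\to N$, which vanishes modulo $\afr$ becomes arbitrarily small after shrinking.
\item A linear map which is an isomorphism modulo $\afr$ becomes an isomorphism after shrinking.
\item Let $\Psi\colon M\to N$ be a polynomial map with $\Psi(0)\equiv0$, whose linear term is an isomorphism modulo $\afr$. After shrinking, $\Psi$ has a zero which vanishes modulo $\afr$.
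\item If $M$ is an associative Banach algebra, idempotents of $M/\afr M$ lift after shrinking.
\end{enumerate}
\end{lemma}
\begin{proof}
By the open mapping theorem, there is $c$ such that every $v\in c_0(\tilde A)$ with coordinates in $\afr$ can be written as $\sum f_iv_i$ with $\|v_i\|\leq c\|v\|$. Its norm over $\tilde A_k$ is then at most $c\|p^k\|\|v\|$. This proves (1). For (2), lift the inverse and apply (1). Parts (3) and (4) follow from (1) and (2) by Newton's iteration.
\end{proof}

\subsection{A representability criterion}
\begin{setting}\label{set:criterion}
Let $B$ be a strongly noetherian Banach ring. Let $S^\bullet$ be a cosimplicial Banach $B$-algebra whose terms are projective Banach modules. A \textit{bundle} over a Banach $B$-algebra $A$ is a cartesian cosimplicial finite projective module over $S_A^\bullet=S^\bullet\hot_BA$. Let $\Bun_n(A)$ be the groupoid of bundles of rank $n$. We assume that the complex of every bundle over every $A\in\Aff_B$ is Fredholm.
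\end{setting}

We use the following theorem of Kedlaya-Liu \cite[Theorem 2.7.7]{KL1}. Consider a commutative square of Banach rings such that $0\to S\to S_1\oplus S_2\to S_{12}\to0$ is strictly exact, $S_2\to S_{12}$ has dense image, and $S\to S_1\oplus S_2$ is surjective on Berkovich spectra. Then finite projective modules glue along this square. Such a square is called a \textit{glueing square}.

\begin{theorem}\label{thm:criterion}
In Setting \ref{set:criterion}, $\Bun_n$ is an Artin stack over $B$.
\end{theorem}
\begin{proof}
\textit{Step 1: descent and the diagonal.}
Since $S^m$ is projective, a simple Laurent cover of $\Spa A$ gives a glueing square for $S^m_A$. Finite \'etale descent is a case of faithfully flat descent. These two kinds of covers suffice for \'etale descent (\cite[Propositions 2.4.20 and 8.2.20]{KL1}).

Let $E,E'$ be bundles over $A$. Apply Lemma \ref{lem:structure} to the bundle $E^\vee\otimes E'$. For every Banach $A$-algebra $A'$ we obtain
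\begin{equation}\label{eq:hom}
\Hom(E_{A'},E'_{A'})=\ker(P^0\otimes_AA'\to P^1\otimes_AA').
\end{equation}
This functor is represented by a closed subspace of an affine space over $A$. The functor of isomorphisms is a closed subspace of $\Hom(E,E')\times\Hom(E',E)$. Thus the diagonal is representable.

It remains to factor a given $E\colon\Spa A\to\Bun_n$ through a formally smooth morphism $\Spa A_2\to\Bun_n$ with $A_2\in\Aff_B$. Indeed, the base changes of such a morphism are locally of finite type and formally smooth, hence smooth.

\textit{Step 2: an approximate lift.}
Write $A=\tilde A/\afr$, where $\tilde A$ is a Tate algebra over $B$. Write $E^0$ as the image of an idempotent $r\times r$ matrix. After shrinking, it lifts to an idempotent $e\in M_r(S^0_{\tilde A})$. We may assume that $e$ has rank $n$, because an idempotent of norm $<1$ is zero. We use subscripts to denote pullbacks to the vertices and faces of a simplex, and we set
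$$L^m=e_0M_r(S^m_{\tilde A})e_m,\qquad \Phi(x)=x_{01}x_{12}-x_{02}\in L^2\quad(x\in L^1).$$
Descent data on the image of $e$ are the invertible zeros of $\Phi$. For $b\in L^0$ and $v\in L^1$, put
$$D_xb=xb_1-b_0x,\qquad D_xv=x_{01}v_{12}-v_{02}+v_{01}x_{12}.$$
The first map is the derivative of change of basis, and the second is the derivative of $\Phi$. Let $g\in L^1$ lift the descent datum of $E$. Modulo $\afr$, the modules $L^m$ form the complex of $E^\vee\otimes E$, and its first two differentials are $D_g$.

We apply Lemma \ref{lem:structure} to this complex. The elementary complex $Q$ lifts to $\tilde A$. We replace $L$ by $L\oplus Q$ and $g$ by $(g,0)$, and we extend $\Phi$ and $D_x$ by the differential of $Q$. A zero of $\Phi$ now has an extra component, which is a cocycle of $Q$. We ignore this component when we form the associated bundle. Modulo $\afr$ we have
$$L^0=P^0\oplus N^0,\qquad L^1=N^0\oplus P^1\oplus N^1,\qquad L^2=N^1\oplus P^2\oplus N^2.$$
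Lift $N^0,N^1$ to $c_0(\tilde A)$ and $P^1$ to $\tilde A^k$. Lift the inclusion and the projections to maps
$$\iota\colon N^0\to L^0,\quad \alpha\colon L^1\to N^0,\quad \beta\colon L^1\to P^1,\quad \pi\colon L^2\to N^1.$$
Then $\alpha D_g\iota$ and $(\alpha,\beta,\pi D_g)$ are isomorphisms modulo $\afr$.

\textit{Step 3: the chart.}
Let $A_1$ be obtained from $\tilde A\langle u_1,\dots,u_k\rangle$ by shrinking along $(\afr,u)$. By Lemma \ref{lem:shrink}, we can find $x\in L^1_{A_1}$, congruent to $g$ modulo $(\afr,u)$, such that
\begin{equation}\label{eq:slice}
\alpha(x-g)=0,\qquad\beta(x-g)=u,\qquad\pi\Phi(x)=0.
\end{equation}
After shrinking again, the matrix component of $x$ is invertible, and
\begin{equation}\label{eq:iso}
\alpha D_x\iota\quad\text{and}\quad(\alpha,\beta,\pi D_x)\quad\text{are isomorphisms.}
\end{equation}
Embed $L^2$ as a summand of $c_0(\tilde A)$, and let $A_2$ be the quotient of $A_1$ by the coordinates of $\Phi(x)$. As $A_1$ is noetherian, $A_2\in\Aff_B$. The element $x$ defines a bundle $E_x$ over $A_2$, whose restriction to $A_2/(\afr,u)=A$ is $E$.

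\textit{Step 4: formal smoothness.}
Let $A'\in\Aff_B$, and let $\bfr\subset A'$ be an ideal of square zero. Suppose we are given $\bar f\colon A_2\to A'/\bfr$ and a lift $E'$ of $\bar f^*E_x$ to $A'$. Put $\bar x=\bar f(x)$. Since $\tilde A$ is smooth over $B$, we can lift $\bar f|_{\tilde A}$ to $A'$. Finite projective modules lift uniquely up to isomorphism, and cocycles of $Q$ lift. Hence $E'$ is given by a lift $x'\in L^1_{A'}$ of $\bar x$ with $\Phi(x')=0$.

For $b\in\bfr N^0_{A'}$, the element $x'+D_{\bar x}\iota b$ is again a zero of $\Phi$, and it defines an isomorphic lift. By \eqref{eq:iso}, we may thus assume $\alpha(x'-g)=0$. There is a unique $\tilde A$-algebra map $f\colon A_1\to A'$ lifting $\bar f$ with $f(u)=\beta(x'-g)$. Now $x'$ and $f(x)$ both solve \eqref{eq:slice}, and they agree modulo $\bfr$. So their difference is killed by $(\alpha,\beta,\pi D_{\bar x})$, and it vanishes by \eqref{eq:iso}. Therefore $f$ factors through $A_2$, and $f^*E_x\cong E'$ as lifts.
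\end{proof}

\section{Period rings with Banach coefficients}
\subsection{Lifting linear maps}
Let $F$ be an algebraically closed perfectoid field of characteristic $p$. Let $I=[\rho',\rho]\subset(0,1)$ have endpoints in $|F^\times|$. For a perfectoid $F$-algebra $R$, let $B_I(R)$ be the completion of $W(R^\circ)[1/p,1/[\varpi]]$, with $\varpi$ a pseudo-uniformizer, for the norm
$$\Big\|\sum_n p^n[x_n]\Big\|=\sup_n\max(\rho'^n,\rho^n)\|x_n\|.$$
Finite sums of this form are dense. Hence the norm of a $\QQ_p$-linear map on $B_I(R)$ can be computed on Teichm\"uller elements. By the homogeneity of Witt addition, every finite or null sequence $(x_j)$ satisfies
\begin{equation}\label{eq:carry}
\Big\|\Big[\sum_j \pm x_j\Big]-\sum_j\pm[x_j]\Big\|\leq\rho\max_j\|x_j\|.
\end{equation}
We put $B=B_I(F)$. This ring is strongly noetherian by \cite{Ked}.

Let $\Pcal$ be the category of affinoid perfectoid spaces $U$ over $F$ for which $\Ocal(U)$ is a Banach space of countable type. Recall that, for each $\eta<1$, such a space has a basis $(r_j)$ with $\|\sum c_jr_j\|\geq\eta\sup|c_j|\|r_j\|$. Moreover, each closed subspace is the image of a projector of norm at most $\eta^{-1}$. For $U\in\Pcal$ and a Banach $B$-algebra $A$, we set
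$$\BB_A(U)=B_I(\Ocal(U))\hot_BA.$$
We fix a real number $\delta$ with $\rho<\delta<1$.

\begin{definition}
Let $u\colon R\to R'$ be an $F$-linear map between perfectoid $F$-algebras. A \textit{lift} of $u$ is a $B$-linear map $\tilde u\colon B_I(R)\to B_I(R')$ such that $\|\tilde u[x]-[ux]\|\leq\delta\|u\|\|x\|$ for all $x\in R$.
\end{definition}

Every lift satisfies $\|\tilde u\|\leq\|u\|$. We always lift algebra maps by functoriality, and scalars $c\in F$ by $[c]$.

\begin{lemma}\label{lem:lift}
For perfectoid $F$-algebras of countable type, the following hold.
\begin{enumerate}
\item The Banach $B$-module $B_I(R)$ is isomorphic to $c_0(B)$ or to some $B^r$.
\item Every $F$-linear map has a lift.
\item If a finite sum $\sum_k\pm u_{k,1}\cdots u_{k,l_k}$ is zero, then the same expression in lifts has norm at most $\delta\max_k\prod_i\|u_{k,i}\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
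Choose $\eta<1$ with $\rho\eta^{-2}\leq\delta$, and a basis $(r_j)$ as above with $1/2\leq\|r_j\|\leq1$. Take finitely many finite sums $b_j=\sum_np^n[c_{nj}]$, and put $\mu=\max\|b_j\|\|r_j\|$. By \eqref{eq:carry}, $\sum b_j[r_j]$ is within $\rho\mu$ of $\sum_np^n[\sum_jc_{nj}r_j]$. The latter has norm at least $\eta\mu>\rho\mu$. Thus $\|\sum b_j[r_j]\|\geq\eta\mu$.

For $x=\sum c_jr_j$, the element $[x]$ is within $\rho\eta^{-1}\|x\|$ of $\sum[c_j][r_j]$. By iteration, the $[r_j]$ span a dense submodule. This proves (1). Define $\tilde u[r_j]=[ur_j]$. This map has norm at most $\eta^{-1}\|u\|$, so $\tilde u[x]$ is within $\rho\eta^{-2}\|u\|\|x\|$ of $\sum[c_jur_j]$, and hence of $[ux]$. This proves (2). For (3), evaluate on $[x]$ and use \eqref{eq:carry}.
\end{proof}

\subsection{Descent}
\begin{proposition}\label{prop:contract}
Let $U\in\Pcal$, and let $M$ be a finite projective $\BB_A(U)$-module. The augmented \v{C}ech complex of $M$ for a $v$-cover $U'\to U$ in $\Pcal$ is contractible as a complex of Banach $A$-modules. The same holds for the alternating complex of a finite rational cover.
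\end{proposition}
\begin{proof}
By base change and passage to summands, we may assume $A=B$ and $M=\BB_B(U)$. The corresponding complex for $\Ocal^+$ is almost exact (\cite[Proposition 8.8]{Sch2}). By the recalled facts on spaces of countable type, the complex for $\Ocal$ has a contraction $h$ with $\|h\|<\delta^{-1}$. By Lemma \ref{lem:lift}, $\|1-d\tilde h-\tilde hd\|<1$. So the null-homotopic chain map $d\tilde h+\tilde hd$ is an automorphism.
\end{proof}

\begin{proposition}\label{prop:descent}
Finite projective $\BB_A$-modules on $\Pcal$ satisfy descent for finite rational covers, and for torsors under second countable profinite groups.
\end{proposition}
\begin{proof}
For rational covers, it suffices to treat the Laurent cover given by $f\in\Ocal(U)$. It yields a glueing square. Exactness is Proposition \ref{prop:contract}, and density is checked on Teichm\"uller elements. The condition on spectra holds because the two rings are the localizations $|[f]|\leq1$ and $|[f]|\geq1$.

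Let $U'\to U$ be a torsor. After applying $\hot_{\QQ_p}\CC_p$, the map $\BB_B(U)\to\BB_B(U')$ becomes a torsor of perfectoid algebras. This shows that $\BB_B$ takes the fiber powers of $U'$ to completed tensor powers. The perfectoid torsor is the completion of a sequence of finite \'etale extensions. By almost purity, the $k$-th step has a linear retraction $x\mapsto\operatorname{Tr}(a_kx)$ of norm at most $1+2^{-k}$. Compose these retractions, apply a projection $\CC_p\to\QQ_p$, and base change to $A$. We obtain an $S$-linear retraction $r$ of $S=\BB_A(U)\to S'=\BB_A(U')$.

Now let $\theta\colon M'\to S'\hot_SM'$ be the coaction given by a descent datum. Coassociativity shows that $q=(r\otimes1)\theta$ is a projector onto $M=\{m\mid\theta m=1\otimes m\}$, and that $(1\otimes q)\theta=\theta$. Hence $\theta$ is inverse to $S'\hot_SM\to M'$. By approximating generators of $M'$, we find a map $S^k\to M$ which is split surjective after base change to $S'$. Applying $r\otimes1$ to a section shows that it is already split surjective.
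\end{proof}

\section{Finiteness of cohomology}
We keep the notation of Section 2. In this section, $A$ is any Banach $B$-algebra.

\subsection{A spectral gap}
\begin{definition}
An endomorphism $u$ of a Banach module $M$ is \textit{hyperbolic} if $z-u$ has an inverse $G=\sum_{k\in\ZZ}G_kz^k$ in $\End(M)\langle z^{\pm1}\rangle$. We call $G$ the \textit{resolvent} and $P=G_{-1}$ the \textit{projector} of $u$.
\end{definition}

Comparing coefficients gives
\begin{equation}\label{eq:riesz}
G_{-k-1}=u^kP,\qquad u^{k+1}G_k=P-1\qquad(k\geq0).
\end{equation}
Thus $P(P-1)=G_{-k-2}G_k\to0$, so $P$ is idempotent. Moreover, $u$ is topologically nilpotent on $PM$, and it has a topologically nilpotent inverse on $(1-P)M$. Conversely, an operator with such a decomposition is hyperbolic. We have $PM=\{x\mid u^kx\to0\}$. A map which intertwines two hyperbolic operators also intertwines their projectors.

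\begin{definition}\label{def:chart}
A \textit{toric chart} is an affinoid $W$ over $F$, with an \'etale map to a torus and an action of a group $\Gamma$ over $F$, of one of the following two types.
\begin{enumerate}
\item[(G)] The coordinates are $T_1,\dots,T_d$, and $\Gamma=\ZZ_p^d$. We are given $\varepsilon\in F$ with $\tau_1=\tau_2=|\varepsilon-1|\in(0,1)$.
\item[(A)] The coordinates are $T_0=\varepsilon,T_1,\dots,T_d$, and $\Gamma=\ZZ_p^d\rtimes\ZZ_p^\times$. An element $a\in\ZZ_p^\times$ sends $\varepsilon$ to $\varepsilon^a$ and fixes the other coordinates. On $W$ we have $\tau_1\leq|\varepsilon-1|\leq\tau_2<1$, where $\tau_2^p<\tau_1$.
\end{enumerate}
In both cases, the $i$-th generator $\gamma_i$ of $\ZZ_p^d$ sends $T_i$ to $\varepsilon T_i$ and fixes the other coordinates.
\end{definition}

For $i\geq1$ put $\gamma_{i,n}=\gamma_i^{p^n}$. In type (A), put also $\gamma_{0,n}=(1+p^2)^{p^{n-2}}\in\ZZ_p^\times$. In all cases, $\gamma_{i,n}$ moves only the coordinate $T_i$, and it multiplies $T_i$ by $\varepsilon^a$ for some $a$ with $v_p(a)=n$. We fix an integer $s\geq0$, an element $\lambda\in F$ and a number $\delta_1$ such that
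$$\delta<\tau_2^{p^{-s}}<|\lambda|<\tau_1^{p^{-s-1}},\qquad \delta/|\lambda|<\delta_1<1.$$
We set $u_{i,n}=(\gamma_{i,n}-1)/[\lambda]$. When this operator is hyperbolic, we write $P_{i,n}$ for its projector.

These projectors commute with each other. Indeed, for $i\geq1$, every $\Gamma$-conjugate of $u_{i,n}$ is $u_{i,n}w$ for a unit $w\in\ZZ_p[[\ZZ_p^d]]$. It has the same projector, as $w^{\pm1}$ are power-bounded. So $P_{i,n}$ commutes with $\Gamma$ for $i\geq1$, and hence with every $P_{j,n}$. We put $P_n=\prod_iP_{i,n}$, where $i$ runs over all coordinates.

\begin{lemma}\label{lem:gap}
Let $W$ be a toric chart. For large $n$, each $u_{i,n}$ is hyperbolic on $\BB_B(W^{\perf})$, with resolvent of norm at most $2$. If $W'\Subset W$ is a rational subset, then for large $n$ the map $\res\circ P_n\colon\BB_B(W^{\perf})\to\BB_B(W'^{\perf})$ is within $\delta_1$ of a map of finite rank.
\end{lemma}
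\begin{proof}
Put $R=\Ocal(W^{\perf})$. Every $f\in\Ocal(W)$ is uniquely $\sum_{0\leq\nu_j<p}f_\nu^pT^\nu$, and $\|f_\nu^p\|\leq c\|f\|$ for a constant $c\geq1$. Taking roots and iterating, we get
$$R=\widehat{\bigoplus}_\alpha\Ocal(W)T^\alpha,\qquad\alpha_j\in\ZZ[1/p]\cap[0,1),$$
and the projections have norm at most $c$. Fix $i$, and write $\gamma=\gamma_{i,n}$ and $q=\gamma(T_i)/T_i$. Let $N_n$ be the norm of $\gamma-1$ on $\Ocal(W)$. It tends to zero, since $\Ocal(W)$ is topologically finitely generated. The expansion of $f$ gives $N_n\leq c\max(N_n^p,\tau_2^{p^n})$. Hence $N_n\leq c\tau_2^{p^n}$ for large $n$.

Let $R_0\subset R$ be the part with $\alpha_i=0$, and let $H=\bigoplus_{0<j<p}R_0T_i^{j/p}$. On $R_0$ we have $\|\gamma-1\|\leq c^2\tau_2^{p^n}$. On $R_0T_i^{j/p}\cong R_0$, the operator $\gamma-1$ becomes
$$(q^{j/p}-1)+q^{j/p}(\gamma-1).$$
The first term is a unit of $\Ocal(W)$ whose inverse has norm at most $\tau_1^{-p^{n-1}}$. As $\tau_2^p<\tau_1$, the operator $\gamma-1$ is invertible on $H$ for large $n$, with inverse of norm at most $c\tau_1^{-p^{n-1}}$.

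Put $m=n+s$. Applying the inverse of Frobenius to $R=R_0\oplus\widehat\bigoplus_{l\geq0}H^{1/p^l}$ gives the $\gamma$-stable decomposition
$$R=R_0^{1/p^m}\oplus\widehat{\bigoplus}_{l\geq m}H^{1/p^l},$$
whose projections have norm at most $c^{1/p^m}$. As $n\to\infty$, the norm of $\gamma-1$ on the first summand is at most $\tau_2^{p^{-s}}+o(1)$. The norm of its inverse on the rest is at most $\tau_1^{-p^{-s-1}}+o(1)$. So $(\gamma-1)/\lambda$ is hyperbolic on $R$, and its resolvent $G$ has norm at most $1+o(1)$.

Lift the coefficients of $G$ to obtain $\tilde G$. By Lemma \ref{lem:lift}, both $(z-u_{i,n})\tilde G$ and $\tilde G(z-u_{i,n})$ are within $\delta/|\lambda|+o(1)$ of $1$. Therefore $u_{i,n}$ is hyperbolic, and its resolvent is within $\delta/|\lambda|+o(1)$ of $\tilde G$.

The product over $i$ of the projectors on $R$ is a projector onto $\Ocal(W)^{1/p^m}$. Its composite with restriction to $W'^{\perf}$ is compact. We approximate this composite by a map which factors through the algebra $F^r$, with the product of the norms of the two factors at most $1+o(1)$. Lifting the two factors proves the last assertion.
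\end{proof}

\subsection{Compactness of restriction}
\begin{setting}\label{set:local}
Let $W$ be a toric chart, and let $W'\subset W$ be a rational subset. We assume that for every $k$ there is a chain $W'=W_k\Subset\dots\Subset W_0=W$ of $\Gamma$-stable rational subsets. Put $S=\BB_A(W^{\perf})$ and $S'=\BB_A(W'^{\perf})$. Let $M$ be a finite projective $S$-module with a semilinear action of $\Gamma$, and put $M'=M\otimes_SS'$.
\end{setting}

\begin{lemma}\label{lem:compact}
For large $n$, the $u_{i,n}$ are hyperbolic on $M$ and $M'$, and $\res\circ P_n\colon M\to M'$ is compact.
\end{lemma}
\begin{proof}
First let $M=S$. By base change we may take $A=B$. For $n'\geq n$, the operator $u_{i,n'}$ is $u_{i,n}$ times a commuting power-bounded operator. Thus $P_{n'}P_n=P_n$. Given a chain of length $k$, we can therefore write
$$\res\circ P_n=(\res_{W_k}P_{n'})\cdots(\res_{W_1}P_{n'})P_n.$$
Taking $n'$ large, we see from Lemma \ref{lem:gap} that this map is within $\delta_1^k\|P_n\|$ of a map of finite rank. As $k$ is arbitrary, it is compact.

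In general, choose $S$-linear maps $\iota\colon M\to S^r$ and $\pi\colon S^r\to M$ with $\pi\iota=1$. By continuity of the action, their commutators with $u_{i,n}$ tend to zero in norm. Let $G_{(n)}$ be the resolvent of $u_{i,n}$ on $S^r$. It is bounded uniformly in $n$, so $\pi G_{(n)}\iota$ is a two-sided inverse of $z-u_{i,n}$ up to $o(1)$. Hence $u_{i,n}$ is hyperbolic on $M$ for large $n$, with uniformly bounded resolvent. The same holds on $M^\vee$ and $M'$.

For every $f\in M^\vee$ we have $u_{i,n}f\to0$. So $P_nf\to f$ by \eqref{eq:riesz} with $k=0$. For large $n$ we can thus choose generators $f_1,\dots,f_r$ of $M^\vee$ in $P_nM^\vee$. They define a split injection $M\to S^r$. On $P_nM^\vee\hot_AP_nM$, the operator $u=u_{i,n}$ acts by $u\otimes1+1\otimes u+[\lambda]u\otimes u$, which is topologically nilpotent. Hence our injection sends $P_nM$ into $(P_nS)^r$. It follows that $P_nM\to M'$ factors through the compact map $(P_nS)^r\to S'^r$.
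\end{proof}

Let $C(\Gamma,M)$ denote the complex of continuous cochains. We use two standard facts, both natural in $M$. First, for an open subgroup $\Gamma'$, restriction and corestriction make $C(\Gamma,M)$ a retract of $C(\Gamma',M)$ up to homotopy. Second, if $\Gamma$ is a successive extension of copies of $\ZZ_p$, then $\ZZ_p$ has a finite free resolution over $\ZZ_p[[\Gamma]]$. In this case $C(\Gamma,M)$ is homotopy equivalent to a bounded complex whose terms are finite sums of copies of $M$. In particular, if $M$ is a projective Banach module, this complex is contractible whenever it is acyclic.

\begin{proposition}\label{prop:local}
In Setting \ref{set:local}, the map $C(\Gamma,M)\to C(\Gamma,M')$ is zero in $\Kcal(A)$.
\end{proposition}
\begin{proof}
In type (A), we first replace $\ZZ_p^\times$ by $1+p^2\ZZ_p$. Fix a large $n$. All decompositions below are made for $M$ and $M'$ at once, and they are compatible with restriction.

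The projector $\prod_{i\geq1}P_{i,n}$ commutes with $\Gamma$. Its kernel is a sum of $\ZZ_p^d$-stable pieces, on each of which some $\gamma_i-1$ is invertible. The kernel is therefore acyclic for $\ZZ_p^d$, and hence for $\Gamma$. So we may replace $M$ by the image $M_1$ of this projector. In type (G), we have $M_1=P_nM$, and Lemma \ref{lem:compact} finishes the proof.

Consider type (A). For $i\geq1$, the operator $\gamma_{i,n}-1$ is topologically nilpotent on $M_1$, so $\gamma_{i,k}\to1$ in norm there. For large $k$ we get operators $\theta_i=\log\gamma_{i,k}$ on $M_1$ with $\exp\theta_i=\gamma_{i,k}$. Put $\gamma=\gamma_{0,n}$, and let $\chi\in1+p^n\ZZ_p$ be the corresponding scalar. Then $\gamma\theta_i=\theta_i\chi\gamma$. We may assume $\|p^n\|<|\lambda|$. For every $j\in\ZZ$, the operator
\begin{equation}\label{eq:twist}
(\chi^j\gamma-1)/[\lambda]=\chi^ju_{0,n}+(\chi^j-1)/[\lambda]
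\end{equation}
is then hyperbolic with projector $P_{0,n}$. The case $j=1$ shows that $\theta_i$ commutes with $P_{0,n}$. Hence the decomposition $M_1=P_nM\oplus M_2$ given by $P_{0,n}$ is stable under the open subgroup $\Gamma'=p^k\ZZ_p^d\rtimes(1+p^n\ZZ_p)$.

The cohomology of $p^k\ZZ_p^d$ on $M_2$ is computed by the Koszul complex of the $\theta_i$. The element $\gamma$ acts on its term of degree $j$ by $\chi^{-j}\gamma$. By \eqref{eq:twist}, $\gamma-1$ acts invertibly on this complex. So $M_2$ is acyclic for $\Gamma'$, and we conclude again by Lemma \ref{lem:compact}.
\end{proof}

\subsection{The global statement}
Below, $\sigma$ runs through $[0,1]\cap\QQ$, and a subscript $J$ denotes the intersection over a nonempty set $J$ of indices.

\begin{definition}\label{def:atlas}
A \textit{toric atlas} of a diamond $Z$ over $F$ consists of open subsets $Z_j^\sigma$, increasing in $\sigma$, with $j$ in a finite set $\Sigma$, and of $\Gamma_j$-torsors $W_j^{\perf}\to Z_j^1$, where $(W_j,\Gamma_j)$ is a toric chart. We require the following.
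\begin{enumerate}
\item The $Z_j^0$ cover $Z$.
\item The preimage of each $Z_i^\sigma$ in $W_j$ is a rational subset.
\item For $j\in J$ and $\sigma<\sigma'$, the preimage of $Z_J^\sigma$ in $W_j$ is relatively compact in that of $Z_J^{\sigma'}$.
\end{enumerate}
\end{definition}

Let $\tilde Z^\bullet$ be the \v{C}ech nerve of $\coprod_jW_j^{\perf}\to Z$. Its terms are finite disjoint unions of torsors over rational subsets of the $W_j^{\perf}$, so they lie in $\Pcal$.

\begin{theorem}\label{thm:finite}
Let $Z$ have a toric atlas, and let $E$ be a cartesian finite projective module over $\BB_A(\tilde Z^\bullet)$. Then the complex $E(\tilde Z^\bullet)$ is Fredholm.
\end{theorem}
\begin{proof}
For $V=Z_J^\sigma$, put $L(V)=E(\tilde Z^\bullet\times_ZV)$. Let $L^\sigma$ be the total complex of the alternating \v{C}ech complex formed by the $L(Z_J^\sigma)$. A first quadrant double complex with contractible rows has a contractible total complex. So by Proposition \ref{prop:contract}, the map $E(\tilde Z^\bullet)\to L^\sigma$ is a homotopy equivalence for every $\sigma$.

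Choose $j\in J$, and let $\tilde V\subset W_j^{\perf}$ be the preimage of $V$. Form the double complex of the two covers $\tilde Z^0\times_ZV$ and $\tilde V$ of $V$. The same argument shows that its total complex is homotopy equivalent to both $L(V)$ and $C(\Gamma_j,E(\tilde V))$, compatibly with restriction. By Proposition \ref{prop:local}, $L(Z_J^{\sigma'})\to L(Z_J^\sigma)$ is zero in $\Kcal(A)$ whenever $\sigma<\sigma'$.

The cardinality of $J$ defines a filtration of $L^\sigma$ with $|\Sigma|$ steps, split in each degree. We have shown that $L^{\sigma'}\to L^\sigma$ is zero in $\Kcal(A)$ on the graded pieces. Since $\Kcal(A)$ is triangulated, a composite of $|\Sigma|$ such maps is zero. This composite is also an isomorphism. Hence $E(\tilde Z^\bullet)$ is zero in $\Kcal(A)$.
\end{proof}

\begin{remark}
By Lemma \ref{lem:structure}, a single complex of finite free $A$-modules computes the cohomology of $E$ after every Banach base change. No noetherian hypothesis on $A$ is needed.
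\end{remark}

\section{Moduli of relative \texorpdfstring{$(\varphi,\Gamma)$}{(phi,Gamma)}-modules}
\subsection{The twistor space}
\begin{lemma}\label{lem:cover}
Let $X$ be smooth and proper over a complete extension of $\QQ_p$. There are affinoid open subsets $V_j^\sigma$, increasing in $\sigma$, with $j$ in a finite set, such that:
\begin{enumerate}
\item the $V_j^0$ cover $X$, and $V_i^\sigma\cap V_j^1$ is rational in $V_j^1$;
\item $V_j^1$ maps to a torus by a composite of rational embeddings and finite \'etale maps;
\item $V_J^\sigma\Subset V_J^{\sigma'}$ for $\sigma<\sigma'$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \cite[Lemma 5.3]{Sch1}, there are finite affinoid covers $(V_j^0)$ and $(V_j)$ with the following properties. The set $V_j^0$ is rational in $V_j$, and its closure lies in $V_j$. Each $V_i\cap V_j$ is rational in $V_j$. Each $V_j$ satisfies (2).

Write $V_j^0=\{|f_l|\leq|g|\}$, and put $V_j^\sigma=\{|f_l|\leq|p|^{-b\sigma}|g|\}$ with $b>0$ rational. By compactness, for small $b$ the set $V_j^1$ lies in the interior of $V_j$ in the Berkovich space of $X$. Then $V_J^\sigma$ lies in the interior of $V_J^{\sigma'}$. This gives (3), because a proper space has no boundary (\cite{Tem}, \cite[Sections 2.5 and 3.1]{Ber}).
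\end{proof}

Now let $X$ be smooth and proper over $C$. Put $F=C^\flat$, and let $\varepsilon=(1,\zeta_p,\dots)\in F$. We regard $X$ as a diamond over $F$.

\begin{lemma}\label{lem:atlas}
The sets $V_j^\sigma$ form a toric atlas of $X$ with charts of type (G).
\end{lemma}
\begin{proof}
Let $\tilde V_j\to V_j^1$ be the $\ZZ_p^d$-torsor of $p$-power roots of the coordinates. Its tilt maps to $(\TT^d_F)^{\perf}$ by a composite of rational embeddings and finite \'etale maps. Completed perfection preserves rational subsets and finite \'etale covers, and induces an equivalence of \'etale sites (\cite[Sections 3.1 and 8.3]{KL1}). So $\tilde V_j^\flat=W_j^{\perf}$ for an affinoid $W_j$ \'etale over $\TT_F^d$, and the action descends to $W_j$.

It remains to transfer relative compactness. An inclusion $V'\subset V$ is relatively compact if and only if the image of $\Ocal(V)^\circ$ in $\Ocal(V')^\circ/\Ocal(V')^{\circ\circ}$ is integral over the residue field of the base (\cite[Section 2.5]{Ber}). These reduction rings are unchanged by tilting. Passing to the torsor, or to the perfection, replaces them by integral extensions. So the condition is preserved.
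\end{proof}

\begin{definition}
For a Banach $B_I(F)$-algebra $A$, an object of $\Tw_{X,n}(A)$ assigns to each $U\in\Pcal$ over $X$ a finite projective $\BB_A(U)$-module of rank $n$, compatibly with base change in $U$.
\end{definition}

The proof of Lemma \ref{lem:lift} shows that $B_{I'}(R)=B_I(R)\hot_{B_I(F)}B_{I'}(F)$ for $I'\subset I$. Frobenius gives isomorphisms $B_I(R)\cong B_{I^p}(R)$, where $I^p=\{r^p\mid r\in I\}$. Hence the definition is compatible with changes of $I$ and with Frobenius, and $\Tw_{X,n}$ lives over $\FF_C$.

\begin{theorem}\label{thm:twistor}
The stack $\Tw_{X,n}$ is an Artin stack over $\FF_C$. Its sections are the vector bundles of rank $n$ on the relative Fargues-Fontaine curve of $X$. For a perfectoid algebra $A$ over the residue field $C$ of $\infty$, its $A$-points are the $v$-vector bundles of rank $n$ on $X\times_C\Spa A$.
\end{theorem}
\begin{proof}
Let $\tilde Z^\bullet$ be the \v{C}ech nerve from Lemma \ref{lem:atlas}. Every $U\in\Pcal$ over $X$ maps to $\tilde Z^0$ after passing to a finite rational cover and a torsor. By Proposition \ref{prop:descent}, $\Tw_{X,n}(A)$ is the groupoid of bundles of rank $n$ for $S^\bullet=\BB_B(\tilde Z^\bullet)$. By Lemma \ref{lem:lift} and Theorem \ref{thm:finite}, we are in Setting \ref{set:criterion}. So Theorem \ref{thm:criterion} gives the first assertion.

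A section is a Frobenius-equivariant system of such bundles over the rings $B_I(F)$. For perfectoid $A$ over $\infty$, the ring $\BB_A(U)$ is the ring of functions on $U^\sharp\times_C\Spa A$. The remaining assertions now follow from $v$-descent of vector bundles on relative curves and on perfectoid spaces (\cite[Section II.2]{FS}).
\end{proof}

\subsection{Arithmetic families}
Let $X$ be smooth and proper over $K$. We regard it as a smooth proper space over $\QQ_p$. For an affinoid perfectoid $U$ over $X$, normalize the norm by $|p|=p^{-1}$. Then $B_I(U)=B_I(\Ocal(U)^\flat)$ is defined as in Section 2, for intervals with endpoints in $p^\QQ$.

\begin{definition}\label{def:arith}
Let $A$ be a Banach $\QQ_p$-algebra. An object of $\Xfrak_{X,n}(A)$ assigns to each pair $(U,I)$ a finite projective $B_I(U)\hot_{\QQ_p}A$-module of rank $n$. These modules carry compatible base change isomorphisms for maps $U'\to U$, for inclusions $I'\subset I$, and for Frobenius.
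\end{definition}

The proof of Proposition \ref{prop:descent} applies to these rings, both for covers of $U$ and for finite covers of $I$ by intervals. Here the exactness of the glueing squares follows from the sheaf property of $B_I(U)$ (\cite[Section 5.3]{KL1}) and the exactness of $\hot_{\QQ_p}A$. In particular, $\Xfrak_{\Spa K,n}(A)$ consists of the $G_K$-equivariant vector bundles on $\FF_{\CC_p}\times\Spa A$. This is the stack of \cite{EGH,Mik2}.

\begin{theorem}\label{thm:arith}
The stack $\Xfrak_{X,n}$ is an Artin stack over $\QQ_p$.
\end{theorem}
\begin{proof}
Apply Lemma \ref{lem:cover} over $\QQ_p$. Let $\tilde V_j\to V_j^1$ be the torsor under $\ZZ_p^d\rtimes\ZZ_p^\times$ obtained by adjoining $\mu_{p^\infty}$ and the $p$-power roots of the coordinates. Choose finitely many families of closed arcs $I_l^\sigma$ in the circle $(0,1)/(r\sim r^p)$. We require that the $I_l^0$ cover the circle, that each $I_l^1$ is shorter than half a period, and that $I_l^\sigma$ lies in the interior of $I_l^{\sigma'}$ for $\sigma<\sigma'$.

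The spaces $\Spa B_{I_l^1}(\tilde V_j)$ cover the relative curve of $X$. Let $S^\bullet$ be the algebra of functions on their \v{C}ech nerve. Each $S^m$ is a finite product of rings $B_I(U)$, where $U$ is a fiber product of the $\tilde V_j$ over $X$ and $I$ is an intersection of arcs. It is a Banach space of countable type over $\QQ_p$, hence projective. By descent, $\Xfrak_{X,n}$ is the stack $\Bun_n$ of $S^\bullet$. By Theorem \ref{thm:criterion} and Lemma \ref{lem:Cp}, it suffices to check the Fredholm condition after applying $\hot_{\QQ_p}\CC_p$.

Put $F=\CC_p^\flat$ and $Z=(X^\diamond\times_{\Fp}\Spa F)/\varphi_X^\ZZ$. The ring $B_I(U)\hot\CC_p$ is perfectoid. Its tilt is the ring of functions on the part of $U^\flat\times\Spa F$ where the radius lies in $I$ (\cite[Section II.1]{FS}). Let $Z_{j,l}^\sigma\subset Z$ be the open subset defined by $V_j^\sigma$ and $I_l^\sigma$. We claim that these sets form a toric atlas.

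As in Lemma \ref{lem:atlas}, $\tilde V_j^\flat$ is the perfection of an affinoid $V_j'$ which is \'etale over the torus over $\Fp((\varepsilon-1))$. The torsor over $Z^1_{j,l}$ is thus the perfection of
$$W_{j,l}=V_j'\times_{\Spa\Fp((\varepsilon-1))}\{\tau_1\leq|\varepsilon-1|\leq\tau_2\}_F.$$
Since the arc is shorter than a period, $\tau_2^p<\tau_1$. So $W_{j,l}$ is a toric chart of type (A). Conditions (1) and (2) of Definition \ref{def:atlas} are clear. For (3), note that the reduction ring of such a fiber product is integral over the subring generated by the reduction rings of its two factors. The criterion used in Lemma \ref{lem:atlas} holds for each factor, so it holds for the product.

We now have $S^\bullet\hot A\hot\CC_p=\BB_{A\hot\CC_p}(\tilde Z^\bullet)$, where $\CC_p$ is the quotient of $B_{[1/p,1/p]}(F)$ given by the untilt. Theorem \ref{thm:finite} finishes the proof.
\end{proof}

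\section{The Betti and de Rham loci}
In this section, $X$ is smooth, proper and connected over $C$, and $\tilde Z^\bullet$ is as in the proof of Theorem \ref{thm:twistor}.

\subsection{Representations of the fundamental group}
By a \textit{$p$-tower} we mean the maximal pro-$p$ \'etale cover $X_\infty$ of a connected finite Galois cover of $X$. We use Scholze's primitive comparison theorem \cite[Theorem 5.1]{Sch1}. It says that for smooth proper $X'$ over $C$, the group $H^i(X',\Fp)$ is finite and $H^i(X',\Fp)\otimes\Ocal_C/p\to H^i(X',\Ocal^+/p)$ is an almost isomorphism. In particular, the Galois group of a $p$-tower is second countable. So the terms of $U^\bullet=\tilde Z^\bullet\times_XX_\infty$ lie in $\Pcal$.

\begin{lemma}\label{lem:small}
Let $B\to A$ be a contractive map of Banach rings, and put $\kappa=\delta^{1/2}$. Then $H^0(\BB_A(U^\bullet))=A$. Every cocycle $g\in GL_n(\BB_A(U^1))$ with $\|g-1\|\leq\kappa^3$ is a coboundary.
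\end{lemma}
\begin{proof}
The colimit of the groups $H^1(X',\Fp)$ along the tower is zero. Hence
$$0\to\Ocal_F\to\Ocal^+(U^0)\to\Ocal^+(U^1)\to\Ocal^+(U^2)$$
is almost exact modulo $p^\flat$. By Frobenius, it is almost exact modulo every $p$-power root of $p^\flat$. Successive approximation shows that a cochain $x$ of degree at most $1$ has distance at most $\|dx\|$ from the image of $d$. Thus there is a contraction in degrees at most $1$, with norm as close to $1$ as we wish. We lift it and base change to $A$. This gives $h$ on the augmented complex $A\to\BB_A(U^\bullet)$, with $\|h\|\leq\kappa^{-1}$ and $\|1-dh-hd\|\leq\kappa$ in degrees at most $1$. The first assertion follows by iteration.

Write $g=1+a$. The cocycle condition says $da=-a_{01}a_{12}$. Changing the basis by $1+ha$ replaces $a$ by an element of norm at most $\max(\kappa\|a\|,\kappa^{-2}\|a\|^2)\leq\kappa\|a\|$. The successive changes of basis converge.
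\end{proof}

Let $V$ be a representation of $\pi_1X$ on a finite projective $A$-module. An open subgroup acts through a pro-$p$ group, so $V$ is trivialized by some $p$-tower. By Proposition \ref{prop:descent}, $V\otimes_A\BB_A$ descends from this tower to a bundle $\Ecal(V)$ on $X$.

\begin{theorem}\label{thm:betti}
The morphism $\Ecal\colon\Rep_n(\pi_1X)\to\Tw_{X,n}$ is an open immersion.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:small}, $V=H^0(X_\infty,\Ecal(V))$ for every $p$-tower which trivializes $V$. Hence $\Ecal$ is fully faithful. For the same reason, a bundle which is trivial on some $p$-tower lies in its essential image.

Let $A\in\Aff_B$ and $E\in\Tw_{X,n}(A)$. Let $\Omega$ be the set of $y\in\Spa A$ such that $E$ is trivial on some $p$-tower after base change to the completed residue field $k(y)$. This condition can be tested over any complete extension of $k(y)$, since $H^0$ commutes with such extensions. So the formation of $\Omega$ commutes with base change. It suffices to show that a trivialization over $k(y)$ implies one over a neighborhood of $y$.

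Describe $E$ on $U^\bullet$ by an idempotent matrix $e$ and a cocycle $g$. Over $k(y)$ there are matrices $a=ea$ and $b=be$ such that
$$ba-1=0,\qquad ab-e=0,\qquad b_0ga_1-1=0.$$
Approximate $a$ and $b$ by matrices over a rational neighborhood $\Spa A'$ of $y$, again with $a=ea$ and $b=be$. The three expressions are then arbitrarily small at $y$. Their entries lie in modules of the form $c_0(A')$ or $A'^r$, so all but finitely many of their coordinates have small norm. Imposing bounds on the remaining coordinates defines a smaller rational neighborhood of $y$. For its quotient norm, the three expressions are small. Then $a$ is a basis of $E(U^0)$, and its cocycle $(ba)_0^{-1}b_0ga_1$ is close to $1$. Now apply Lemma \ref{lem:small}.
\end{proof}

\subsection{Integrable connections}
Suppose that $X=X_0\times_KC$. We choose the cover $V_j=V_j^1$ and its coordinates over $K$. Let $\xi$ generate the kernel of $W(\Ocal_F)\to\Ocal_C$, and put $t=\log[\varepsilon]$.

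Let $D$ be a small connected affinoid neighborhood of $\infty$. We shrink it along $(\xi)$ as in Lemma \ref{lem:shrink}, always keeping the connected component of $\infty$. The ring $\Ocal(D)$ is a principal ideal domain (\cite[Corollary II.1.12]{FS}), so projective Banach modules over it are $\xi$-adically separated. We may assume that $K\subset C$ lifts to $\Ocal(D)$, and that $\infty$ is the only zero of $t$ on $D$. For $A\in\Aff_{\Ocal(D)}$, a subscript $A$ denotes base change from $K$.

\begin{definition}
For an integer $a\geq0$, let $\Conn_n^a(A)$ be the groupoid of vector bundles $\Fcal$ of rank $n$ on $X_{0,A}$, with an $A$-linear integrable connection, which satisfy the following condition. For all $j\in J$ and every coordinate $T_i$ of $V_j$, put $\nabla_i=\nabla(T_i\partial/\partial T_i)$. Then $p^a\nabla_i$ is topologically nilpotent on $\Fcal(V_{J,A})$.
\end{definition}

Every connection over an affinoid base satisfies this condition for large $a$. The condition is stable under base change. It is also stable under square-zero deformations, because topological nilpotence is stable under extensions.

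\begin{theorem}\label{thm:dR}
For every $a$ and for $D$ small enough, there is a morphism $\RH\colon\Conn_n^a\to\Tw_{X,n}$ over $D$ which is formally \'etale over $D^*$.
\end{theorem}
\begin{proof}
\textit{Step 1: lifting the charts.}
Let $V=V_J$, with the coordinates of some $j\in J$, and let $\tilde V\to V_C$ be the corresponding torsor. Put $S_A=\BB_A(\tilde V)$. The ring $\Ocal(V)$ has a presentation over the torus by polynomial equations with invertible Jacobian (\cite[Proposition 1.7.1]{Hub}). Lift its generators to $W(\Ocal^+(\tilde V^\flat))$ and apply Lemma \ref{lem:shrink}. We obtain a unique lift
$$f_j\colon\Ocal(V)\to S_{\Ocal(D)},\qquad T_i\mapsto[T_i^\flat],$$
of the natural map modulo $\xi$. By uniqueness, these lifts are compatible with restriction, and $\gamma_if_j=f_j\exp(tT_i\partial/\partial T_i)$. After shrinking, we have
\begin{equation}\label{eq:decomp}
S_A=\widehat{\bigoplus}_\alpha\Ocal(V_A)[T^\flat]^\alpha,\qquad\alpha_i\in\ZZ[1/p]\cap[0,1).
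\end{equation}
Indeed, this holds for $A=\Ocal(D)/\xi$, so it holds for $A=\Ocal(D)$ by Lemma \ref{lem:shrink} (2).

\textit{Step 2: the functor.}
For $\Fcal\in\Conn_n^a(A)$, the Taylor series $\exp(\sum_iz_i\nabla_i)$, with $z_i=\log(T_i'/T_i)$, converges for $|z_i|\leq|p|^{a+2}$. So the formal Taylor isomorphism extends to a polydisc bundle around the diagonal of $V\times V$, whose radius depends only on $a$ and the cover. A function on a polydisc bundle is determined by its expansion along the zero section. Hence these isomorphisms are independent of the coordinates and satisfy the cocycle condition, on smaller polydisc bundles which are again independent of $\Fcal$.

On each component of $\tilde Z^1$ and $\tilde Z^2$, the pullbacks of the maps $f_j$ agree modulo $\xi$. After shrinking $D$, they therefore factor through these polydisc bundles. Pulling back the Taylor isomorphisms gives a descent datum on the modules $f_j^*\Fcal$. This defines $\RH(\Fcal)$. Its value on $\tilde V$ is $\Fcal(V_A)\otimes_{\Ocal(V_A)}S_A$, on which $\gamma_i$ acts by $\exp(t\nabla_i)\otimes\gamma_i$.

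We shrink $D$ so that $(\exp(t\nabla_i)-1)/p^2$ is topologically nilpotent for every $\Fcal$ in $\Conn^a_n$, and also for the trivial connection. For nonzero $\alpha_i$, the element $[\varepsilon]^{\alpha_i}-1$ divides $p$ in $W(\Ocal_F)/\xi$. So it divides $p+\xi y$ in $W(\Ocal_F)$ for some $y$. Once $\xi/p^2$ is power-bounded on $D$, all the elements $p/([\varepsilon]^{\alpha_i}-1)$ lie in one bounded subring of $\Ocal(D)$.

\textit{Step 3: formal \'etaleness.}
Assume that $t$ is invertible in $A$. Let $\bfr\subset A$ have square zero, and let $\bar\Fcal\in\Conn^a_n(A/\bfr)$. We must compare the groupoids of lifts of $\bar\Fcal$ and of $\RH(\bar\Fcal)$. Both satisfy descent for the cover $(V_j)$, so we may work on $V=V_J$. Put $\bar M=\bar\Fcal(V_{A/\bfr})$.

First, lifts of the connection are equivalent to lifts of $\bar M$ as a semilinear $\Gamma$-module over $\Ocal(V_A)$. Indeed, on any lift of the second kind, $(\gamma_i-1)/p^2$ is topologically nilpotent. The operators $t^{-1}\log\gamma_i$ are therefore defined. They commute and satisfy the Leibniz rule, and this construction is inverse to $\nabla_i\mapsto\exp(t\nabla_i)$.

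Second, we compare lifts of semilinear $\Gamma$-modules over $\Ocal(V_A)$ and over $S_A$. Put $N=\End(\bar M)\hot_{A/\bfr}\bfr$. Automorphisms, isomorphism classes and obstructions are governed by $H^0$, $H^1$ and $H^2$ of $\Gamma$. By \eqref{eq:decomp}, the coefficients are $N$ in the first case and $\widehat\bigoplus_\alpha N[T^\flat]^\alpha$ in the second. If $\alpha_i\neq0$, then $\gamma_i-1$ acts on the summand of index $\alpha$ by
$$([\varepsilon]^{\alpha_i}-1)\Big(1+\frac{p[\varepsilon]^{\alpha_i}}{[\varepsilon]^{\alpha_i}-1}\cdot\frac{\gamma_i|_N-1}{p}\Big).$$
The operator $(\gamma_i|_N-1)/p$ is topologically nilpotent, as this property passes to duals and tensor products. So $\gamma_i-1$ is invertible on these summands, with inverse bounded independently of $\alpha$. Hence the sum over $\alpha\neq0$ is acyclic, and the two groupoids of lifts are equivalent.
\end{proof}

\begin{corollary}\label{cor:RH}
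Let $\LL$ be a de Rham $\ZZ_p$-local system of rank $n$ on $X_0$, and put $\Fcal=D_{\dR}(\LL)$. For $a$ large and $D$ small, $\RH(\Fcal)\cong\Ecal(\LL)$ over $D^*$. Hence the section $\Fcal$ of $\Conn^a_n|_{D^*}$ has an open neighborhood on which $\RH$ is a formally \'etale morphism to $\Rep_n(\pi_1X)$.
\end{corollary}
\begin{proof}
Put $E=\Ecal(\LL\otimes\Ocal(D))$ and $E'=\RH(\Fcal\otimes\Ocal(D))$. On $\tilde V$, the sheaf $\Ocal\BB_{\dR}^+$ is $\BB^+_{\dR}[[T_i-[T_i^\flat]]]$ (\cite[Proposition 6.10]{Sch1}). By Taylor's formula, the $\xi$-adic completion of $E'$ is therefore $(\Fcal\otimes\Ocal\BB_{\dR}^+)^{\nabla=0}$. Since $\LL$ is de Rham, the completions of $E$ and $E'$ become isomorphic after inverting $\xi$. So there are maps $u,v$ between these completions with $vu=\xi^N$ and $uv=\xi^N$.

By \eqref{eq:hom}, $\Hom(E,E')$ is a finite $\Ocal(D)$-module, and the module of maps between the completions is $\Hom(E,E')\otimes_{\Ocal(D)}B_{\dR}^+$. The same holds for the other pairs. Choose $u'\colon E\to E'$ and $v'\colon E'\to E$ which agree with $u$ and $v$ modulo $\xi^{N+1}$ in these modules. Then $v'u'$ is a unit of $\End(E)\otimes B_{\dR}$. It is thus a unit of the finite-dimensional algebra $\End(E)\otimes\operatorname{Frac}\Ocal(D)$, and likewise for $u'v'$. So $u'$ is an isomorphism outside finitely many points of $D$. We shrink $D$ to remove those other than $\infty$.

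The last assertion follows from Theorem \ref{thm:betti} and Theorem \ref{thm:dR}, by taking the preimage of $\Rep_n(\pi_1X)$ under $\RH$.
\end{proof}

\end{document}
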